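\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Cc}{\mathfrak{C}}
\newcommand{\lsl}{\mathfrak{sl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
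\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On discrete groups acting on $p$-adic $A_2$-buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a rank two analogue of Ihara's theorem: a finitely generated
discrete subgroup of $\PGL_3(\QQ_p)$ is virtually a free product of groups
$\ZZ\times F_n$, or it acts minimally on the flags of the projective
plane. A group which is not virtually such a free product has no
two-parameter family of faithful deformations, and it is weakly convex
cocompact only if it is a lattice. For every $p$-adic field $\KK$, the
discrete and faithful representations of a closed hyperbolic surface group
in $\SL_3(\KK)$ form a nowhere dense set.
\end{abstract}

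\maketitle

\section*{Introduction}

By a theorem of Ihara \cite{Iha}, a torsion-free discrete subgroup of
$\PGL_2(\QQ_p)$ is free. Little is known for $\PGL_3$, where the tree is
replaced by a Euclidean building $X$ of type $A_2$. The classical examples
of discrete subgroups are the lattices, the free groups $F_n$, and the
products $\ZZ\times F_n$ contained in $\GL_2$. Douba, Kubrak and Tsouvalas
\cite{DKT} recently added $\ZZ^2*\ZZ$ to this list, by playing ping-pong in
the projective plane. The question whether closed surface groups occur as
discrete linear groups over non-Archimedean local fields is discussed in
\cite{FLSS,Tso}.

Actions of surface groups on $A_2$-buildings which are not locally compact
are, on the other hand, abundant: they arise when Hitchin representations
in $\SL_3(\RR)$ degenerate. Convexity is too rigid a notion to describe
them \cite{KL,Qui}, and Parreau introduced \emph{weak convexity} as a
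substitute. From her classification of triples of ideal chambers
\cite{ParT}, she obtained invariant cocompact weakly convex complexes for
large families of actions of punctured surface groups, over any ultrametric
field \cite{ParI}. Loftin, Tamburelli and Wolf \cite{LTW} found weakly
convex surfaces for closed surface groups, in buildings which are not
locally compact. One may then ask which groups can be obtained over $\QQ_p$
by ping-pong or by weak convexity, and whether the Hitchin component has a
$p$-adic counterpart, that is, an open set of discrete and faithful
representations.

In this article we answer these questions. Our main result is a
classification, up to finite index, of the finitely generated groups which
embed discretely in $\PGL_3(\QQ_p)$ with a limit set smaller than the whole
flag variety.

Let us state the results. We say that a group is \emph{of Schottky type} if
it has a finite index subgroup isomorphic to
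\[(\ZZ\times F_{n_1})*\cdots*(\ZZ\times F_{n_r}),\qquad r\geq0,\ n_i\geq0.\]

\begin{theorem}[Limit sets]\label{t:limit}
Let $\Gamma$ be a finitely generated discrete subgroup of $\PGL_3(\QQ_p)$.
Then $\Gamma$ is of Schottky type, or every orbit of $\Gamma$ in the space
of flags of $\PP(\QQ_p^3)$ is dense.

Conversely, every finite free product of groups $\ZZ\times F_n$ embeds in
$\PGL_3(\QQ_p)$ as a discrete subgroup with a nonempty wandering open set
in $\PP(\QQ_p^3)$.
\end{theorem}

In particular, a finitely generated discrete subgroup which is not minimal
on flags is finitely presented, and it is virtually free unless it contains
$\ZZ^2$.

The distance of $X$ has a refinement with values in the closed Weyl chamber
$\ov\Cc$. Following \cite{ParI}, a \emph{$\Cc$-geodesic} is a path along
which this vector distance is additive, and a subset is \emph{weakly
convex} if any two of its points are joined inside it by a $\Cc$-geodesic.
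We call a discrete group \emph{weakly convex cocompact} if it acts
cocompactly on a nonempty weakly convex subset of $X$. The following is a
weakly convex version of the rigidity theorems of Kleiner--Leeb and Quint.

\begin{theorem}[Weak convexity]\label{t:convex}
A weakly convex cocompact subgroup of $\PGL_3(\QQ_p)$ is of Schottky type
or is a cocompact lattice.

Over any non-Archimedean local field $\KK$, a torsion-free word hyperbolic
weakly convex cocompact subgroup of $\PGL_3(\KK)$ is virtually free.
\end{theorem}

We next consider deformations. Let $(\rho_t)$ be an analytic family of
representations of $\Gamma$, with $t$ near $0$ in $\KK^n$. Its \emph{rank}
is the rank of its derivative $\KK^n\to H^1(\Gamma,\lsl_3(\KK))$ at $0$.

\begin{theorem}[Instability]\label{t:def}
Let $\Gamma$ be a finitely generated discrete subgroup of $\PGL_3(\QQ_p)$
which is not of Schottky type. Let $(\rho_t)$ be an analytic family of rank
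at least $2$ such that $\rho_0$ is the inclusion. Then $\rho_t$ is not
injective for some $t$ arbitrarily close to $0$.
\end{theorem}

\begin{theorem}[No $p$-adic Hitchin component]\label{t:surf}
Let $\Sigma$ be a closed orientable surface of genus at least $2$, and
$\KK$ a finite extension of $\QQ_p$. The discrete and faithful
representations form a closed nowhere dense subset of
$\Hom(\pi_1\Sigma,\SL_3(\KK))$.
\end{theorem}

These two results are in the spirit of Sullivan's stability theorem
\cite{Sul}; see \cite{CLP} for instability results on certain free
subgroups of $\SL_3(\RR)$. We do not decide whether the set in
Theorem~\ref{t:surf} is empty. Our results say that a discrete closed
surface group in $\SL_3(\QQ_p)$, if there is one, has full limit set, has
no cocompact weakly convex subset, and is destroyed by arbitrarily small
deformations. Note that $\QQ_p$ cannot simply be replaced by an extension
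in Theorem~\ref{t:limit} or in the first part of Theorem~\ref{t:convex},
because of the lattices defined over subfields.

All four theorems come from one construction. The powers of an element of
$\Gamma$ translating a singular line of $X$ accumulate, after rescaling, on
the projection of the plane from a point onto a line $D$. When two such
singular lines share an edge, the projections compose to perspectivities.
These generate a group of projectivities of $D$, all of whose elements are
limits of elements of $\Gamma$. We show that this group is nondiscrete and
nonelementary for a suitable $D$, unless $\Gamma$ is of Schottky type
(Theorem~\ref{t:key}). The proof is a maximum principle on finite
subcomplexes of $\Gamma\backslash X$, and works over every non-Archimedean
local field.

For cocompact lattices, the projectivity group of the plane at infinity was
related to the flow along singular lines by Bader, Caprace and L\'ecureux
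\cite{BCL}. Recurrence in $2$-complexes without free edges is used as in
Ballmann and Brin \cite{BB}. Dey and Hurtado \cite{DH} proved that
Zariski-dense subgroups of $\SL_3(\ZZ)$ containing $\ZZ^2$, or an element
of infinite order with a nonreal eigenvalue, are minimal on real flags.
Proposition~\ref{p:min} below is a criterion of the same kind.

\section{Preliminaries}

Throughout, $\KK$ is a non-Archimedean local field with valuation ring
$\cO$, uniformizer $\varpi$ and residue characteristic $p$. We put
$V=\KK^3$ and $G=\PGL(V)$. Points and lines of $\PP=\PP(V)$ are also
regarded as subspaces of $V$.

\subsection{The building}
See \cite{AB,ParT}. The vertices of $X$ are the homothety classes $[L]$ of
lattices of $V$. There is an oriented edge from $[L]$ to $[L']$ when
$L'\subset L$ and $L/L'$ has length one. The sides of each triangle form an
oriented cycle. The link of $[L]$ is the incidence graph of the projective
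plane $\PP(L/\varpi L)$: the incoming edges are its points, the outgoing
edges are its lines, and the triangles are its flags. The distance
$d([L],[L'])$ in the $1$-skeleton is the least $n$ such that
$\varpi^nL\subset L'\subset L$ for some representatives. It is the value of
the highest root on the vector distance. A torsion-free discrete subgroup
of $G$ acts freely on the cells of $X$.

\subsection{Walls, strips and transverse trees}\label{s:walls}
A \emph{pair} $\omega=(v,D)$ consists of a point $v$ and a line $D$ with
$v\notin D$. We denote by $E_\omega\in\End(V)$ the projection onto $D$
along $v$, and by $X_D$ the tree of lattice classes of $D$. The ends of
$X_D$ are the points of $D$.

The classes $[M\oplus N]$, for lattices $M$ of $D$ and $N$ of $v$, span a
subcomplex $P_\omega=X_D\times\RR$ of $X$. For a vertex $t=[M]$ of $X_D$,
the line $\{t\}\times\RR$ is the oriented edge path
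$([M\oplus\varpi^nN])_{n\in\ZZ}$, which goes from $v$ to $D$. We call it a
\emph{wall} with pair $\omega$. The product of an edge of $X_D$ with $\RR$
is a \emph{strip}. Since local geodesics of $X$ are geodesics, a
bi-infinite oriented edge path is a wall if and only if, at each vertex,
the incoming point is not on the outgoing line.

Let $e$ be an edge of the wall $\{t\}\times\RR$. All the triangles of $X$
containing $e$ lie in $P_\omega$, and they correspond bijectively to the
edges of $X_D$ at $t$. We say that such a triangle \emph{points to} an end
$z$ if the corresponding edge starts the ray from $t$ to $z$.

\subsection{Endomorphisms of wall type}
We say that $A\in\End(V)$ is \emph{of wall type} if its eigenvalues satisfy
$|\lambda_1|=|\lambda_2|>|\lambda_3|$, where $\lambda_3=0$ is allowed. Then
$\lambda_3\in\KK$. We denote by $E(A)$ the projection along the eigenline
of $\lambda_3$ onto the complementary invariant plane. If $g\in G$
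translates forward a wall with pair $\omega$, then any matrix $A$
representing $g$ is of wall type and $E(A)=E_\omega$.

\begin{lemma}\label{l:power}
If $A$ is of wall type, then $E(A)$ is a limit of scalar multiples of
positive powers of $A$.
\end{lemma}

\begin{proof}
Write $A=\diag(A_1,\lambda_3)$ in a suitable basis. The eigenvalues of
$A_1^2/\det A_1$ are units, so this matrix generates a relatively compact
subgroup of $\GL_2(\KK)$. Hence some positive power $B$ of $A^2/\det A_1$
is congruent to $\diag(1,1,0)$ modulo $\varpi$. As $B$ is block diagonal,
$B^{p^j}$ tends to $\diag(1,1,0)$.
\end{proof}

\subsection{Subgroups of \texorpdfstring{$\PGL_2$}{PGL2}}
A subgroup of $\PGL_2(\KK)$ is \emph{nonelementary} if it fixes no point of
the tree and preserves no set of one or two ends. Equivalently, it contains
two hyperbolic elements with no common fixed end. We write $\PSL_2(\KK)$
for the image of $\SL_2(\KK)$. The following fact is standard.

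\begin{lemma}\label{l:dense}
Let $\KK$ be a finite extension of $\QQ_p$ and let $H\subset\PGL_2(\KK)$ be
a nondiscrete nonelementary subgroup. If the traces of $\Ad(H)$ generate
$\KK$ over $\QQ_p$, then the closure $\ov H$ contains $\PSL_2(\KK)$.
\end{lemma}

\begin{proof}
Let $R$ be the $\QQ_p$-algebra spanned by $\Ad(H)$. As $H$ is Zariski
dense, $R$ spans $\End_\KK(\lsl_2(\KK))$ over $\KK$. So $R$ has no nonzero
nilpotent ideal, and its center is a subfield $\KK'$ of $\KK$. Thus $R$ is
central simple over $\KK'$ and $R\otimes_{\KK'}\KK=\End_\KK(\lsl_2(\KK))$.
The traces lie in $\KK'$, so $\KK'=\KK$. The Lie algebra of the $p$-adic
Lie group $\ov H$ is a nonzero $R$-submodule of $\lsl_2(\KK)$, hence
$\ov H$ is open. Conjugating by the powers of a hyperbolic element, we see
that $\ov H$ contains the two unipotent groups fixing its ends. These
generate $\PSL_2(\KK)$.
\end{proof}

\section{Projectivities of a discrete group}

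\subsection{Definition}
Let $\Gamma$ be a subgroup of $G$. Let $\cS$ be the smallest subset of
$\End(V)$ which contains all matrices representing elements of $\Gamma$,
and is closed under products and under $A\mapsto E(A)$ for $A$ of wall
type. By Lemma~\ref{l:power}, every element of the closure $\ov\cS$ is a
limit of matrices representing elements of $\Gamma$. A pair $\omega$ is
\emph{admissible} if $E_\omega\in\cS$.

\begin{definition}
Let $\omega=(v,D)$ and $\omega'=(v',D')$ be admissible. A
\emph{projectivity} from $\omega$ to $\omega'$ is a linear isomorphism
$h:D\to D'$, taken up to scalars, such that $hE_\omega$ and
$h^{-1}E_{\omega'}$ belong to $\cS$.
\end{definition}

Projectivities can be composed and inverted, and they induce isometries of
the transverse trees. Those from $\omega$ to itself form a subgroup
$H_\omega$ of $\PGL(D)$. Each $\gamma\in\Gamma$ restricts to a projectivity
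from $\omega$ to $\gamma\omega$.

\subsection{Two periodic walls with a common edge}
\emph{From here to the end of Section~\ref{s:cores}, $\Gamma$ is discrete
and torsion-free.} A wall or a strip is \emph{periodic} if it is translated
by a nontrivial element of $\Gamma$. The pair of a periodic wall is
admissible.

\begin{proposition}\label{p:two}
Let $W=\{t\}\times\RR$ and $W'=\{t'\}\times\RR$ be periodic walls with
pairs $\omega=(v,D)$ and $\omega'=(v',D')$, having a common edge $e$.
\begin{enumerate}
\item We have $v\notin D'$ and $v'\notin D$. The perspectivities
$h,h':D\to D'$ with respective centers $v,v'$ are projectivities from
$\omega$ to $\omega'$.
\item Both send $t$ to $t'$, and respect the identifications of the edges
at $t$ and at $t'$ with the triangles containing $e$.
\end{enumerate}
Suppose moreover that $W\neq W'$.
\begin{enumerate}[resume]
\item We have $v\neq v'$ and $D\neq D'$. The only fixed points in $D$ of
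$\theta=h'^{-1}h\in H_\omega$ are $D\cap D'$ and $D\cap vv'$.
\item The group $H_\omega$ is not discrete, and $\Gamma$ fixes neither $v$
nor $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $e$ as $L\supset L'$, where $L=M\oplus N=M'\oplus N'$ and
$L'=M\oplus\varpi N=M'\oplus\varpi N'$ are the decompositions given by
$\omega$ and $\omega'$. The images of $M$ and $M'$ in $L/\varpi L$ both
equal $L'/\varpi L$. Hence $L=M'\oplus N=M\oplus N'$, and in particular
$v\notin D'$ and $v'\notin D$. The endomorphism $A=E_{\omega'}E_\omega$
kills $v$ and maps $M'$ onto itself. It is therefore of wall type, and
$hE_\omega=E(A)$ lies in $\cS$. So does
$h^{-1}E_{\omega'}=E_\omega E_{\omega'}$. The map $h$ sends $M$ onto $M'$,
and moves each vector of $M$ by an element of $N\cap L'=\varpi N$. Thus it
induces the identity of $L'/\varpi L$, whose one-dimensional subspaces are
the triangles containing $e$. Exchanging the two walls gives the same
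properties for $h'$. This proves (i) and (ii).

Let $g,g'\in\Gamma$ translate $W,W'$ forward. If $v=v'$ or $D=D'$, the two
walls share a ray. Powers of $g$ and $g'$ with the same translation length
then agree at a vertex, so they are equal, and $W=W'$. For a point
$a\in D$, the lines $va$ and $v'a$ meet $D'$ at the same point exactly when
$a\in D'$ or $va=v'a$. This proves (iii); in particular $\theta\neq1$.

The fixed points of $g'$ lie in $D'\cup\{v'\}$, so $g'v\neq v$. Dually
$g'D\neq D$. Finally, replace $g'$ by a power such that $g'e$ is not in
$W$, and put $\gamma_n=g^ng'g^n$. Follow $W$ from $g^{-n}e$ to $g^ne$, then
follow $g^nW'$ up to $g^ng'e=\gamma_n(g^{-n}e)$. The translates of this
path under $\langle\gamma_n\rangle$ form a periodic wall $W_n$, since any
two consecutive edges lie on a translate of $W$ or $W'$. This wall contains
$e$ and differs from $W$, and its pair tends to $\omega$. Applying (iii) to
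$W$ and $W_n$, we get nontrivial elements of $H_\omega$ tending to $1$.
\end{proof}

\section{Cores}\label{s:cores}

In this section we prove the following result.

\begin{theorem}\label{t:key}
Let $\Gamma\subset G$ be finitely generated, discrete, torsion-free, and
not of Schottky type. Then there is a periodic wall, with pair
$\omega=(v,D)$, such that $H_\omega$ is nondiscrete and nonelementary and
$\Gamma$ fixes neither $v$ nor $D$.
\end{theorem}

A \emph{core} is a nonempty union $Y$ of finitely many $\Gamma$-orbits of
closed triangles, in which each edge lies in at least two triangles. The
number of triangles of $Y$ containing an edge is its \emph{valence}. Two
triangles are \emph{adjacent} if they share an edge, and the
\emph{components} of $Y$ are taken for this adjacency. A component is
\emph{split} if it has the form $T\times\RR\subset P_\omega$, for a pair
$\omega=(v,D)$ and a subtree $T$ of $X_D$. Theorem~\ref{t:key} is the
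combination of Propositions~\ref{p:split} and~\ref{p:nonsplit}.

\subsection{Periodic strips}
Let $Y$ be a core. For each edge $c$ of $Y$ choose, $\Gamma$-equivariantly,
a permutation $\sigma_c$ without fixed points of the triangles of $Y$
containing $c$. A \emph{marked triangle} $(\tau,e)$ is a triangle of $Y$
with one of its sides. Let $c$ be the side following $e$ in $\tau$, let
$\tau'=\sigma_c\tau$, and let $e'$ be the side following $c$ in $\tau'$.
The formula $\Phi(\tau,e)=(\tau',e')$ defines a $\Gamma$-equivariant
permutation of the marked triangles.

\begin{lemma}\label{l:strip}
Let $(\tau_i,e_i)=\Phi^i(\tau,e)$. The triangles $\tau_i$ form a periodic
strip, whose boundary walls are $(e_{2i})_i$ and $(e_{2i+1})_i$. For a
suitable choice of the $\sigma_c$, this strip contains any given triangle
of $Y$ adjacent to $\tau$ along a side other than $e$.
\end{lemma}

\begin{proof}
The edge $e_i$ ends at the vertex where $e_{i+2}$ starts. In the link of
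this vertex, $\tau_i,\tau_{i+1},\tau_{i+2}$ form a path of length three
without backtracking, so the point $e_i$ is not on the line $e_{i+2}$. The
even and the odd edges therefore form two walls. They stay at distance one
from each other, so they have the same pair and bound a strip, which is the
union of the $\tau_i$. There are finitely many marked triangles modulo
$\Gamma$, so $(\tau_{2n},e_{2n})=g(\tau,e)$ for some $n\geq1$ and
$g\in\Gamma$, and $g$ translates the strip. For the last assertion, note
that $\sigma_c$ can send any given triangle at $c$ to any other.
\end{proof}

\subsection{Split cores}

\begin{proposition}\label{p:split}
Suppose that $\Gamma$ is finitely generated and that all components of all
cores are split. Then $\Gamma$ is of Schottky type.
\end{proposition}

\begin{proof}
We first show that the stabilizer of a component $T\times\RR$ is virtually
$\ZZ\times F_n$. It acts freely and cocompactly on the component. A
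decomposition of the component into parallel strips is determined by the
direction of its walls in one triangle. So a subgroup $\Delta$ of index at
most $3$ preserves the decomposition, and acts on $T$ and by translations
on $\RR$. The stabilizer in $\Delta$ of a vertex $t$ of $T$ is an infinite
cyclic group $\langle g\rangle$. As $T$ is locally finite, each
$\delta\in\Delta$ satisfies $\delta g^a\delta^{-1}=g^b$ for some
$a,b\neq0$, and the action on $\RR$ gives $a=b$. Since $\Delta$ is finitely
generated, some power $z\neq1$ of $g$ is central. The quotient
$\Delta/\langle z\rangle$ acts cocompactly with finite stabilizers on the
subtree spanned by $\Delta t$, so it is virtually free. Central extensions
of free groups split, and the claim follows.

Now let $B$ be a finite connected subcomplex of $\Gamma\backslash X$. If an
edge occurs exactly once as a side of a triangle of $B$, we collapse this
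triangle through this edge, and we repeat as long as possible. The preimage
in $X$ of the remaining triangles is empty or a core. Let $Y_1,\dots,Y_r$
represent the orbits of its components, and let $\Gamma_i$ be the
stabilizer of $Y_i$. Distinct components have no common edge. So the
collapsed complex is obtained from the disjoint union of a graph and the
$\Gamma_i\backslash Y_i$ by identifying vertices. As the $Y_i$ are
contractible,
\begin{equation}\label{e:free}
\pi_1B\simeq\Gamma_1*\cdots*\Gamma_r*F_m .
\end{equation}

Exhaust $\Gamma\backslash X$ by such subcomplexes
$B_0\subset B_1\subset\cdots$, with $\pi_1B_0\to\Gamma$ onto. Let $Q_n$ be
the image of $\pi_1B_0$ in $\pi_1B_n$. Then $\Gamma$ is the direct limit of
the surjections $Q_n\to Q_{n+1}$. By a theorem of Nisnevich
\cite[Ch.~2]{Weh}, a free product of linear groups of degree $k$ and of the
same characteristic is linear of degree $k+1$ in that characteristic. So
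all the finitely generated groups $Q_n$ embed in a single $\GL_N(\Omega)$,
with $\Omega$ algebraically closed of infinite transcendence degree. The
decreasing sequence of algebraic sets $\Hom(Q_n,\GL_N(\Omega))$ is
eventually constant. For large $n$, a faithful representation of $Q_n$ thus
factors through all later terms, and $Q_n\simeq\Gamma$.

Hence $\Gamma$ embeds in a group of the form \eqref{e:free}. Choose in each
$\Gamma_i$ a finite index normal subgroup $\Delta_i$ contained in some
$\ZZ\times F_n$. By the theorems of Kurosh and Grushko, the kernel of
$\Gamma\to\prod_i\Gamma_i/\Delta_i$ is a finite free product of finitely
generated subgroups of groups $\ZZ\times F_n$. Each of these is free or is
the product of $\ZZ$ and a free group.
\end{proof}

\subsection{Nonsplit cores}

\begin{proposition}\label{p:nonsplit}
If some component of some core is not split, the conclusion of
Theorem~\ref{t:key} holds.
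\end{proposition}

\begin{proof}
Let $Y$ be the core formed by the translates of a nonsplit component.
Choose an edge $e_0$ of maximal valence in $Y$, and a periodic strip of $Y$
with $e_0$ on its boundary. Let $\omega_0$ be the pair of this strip. Let
$\cW$ be the set of periodic walls of $Y$ whose pair is joined to
$\omega_0$ by a projectivity, and let $\cE$ be the set of their edges. Both
sets are $\Gamma$-invariant. If one boundary wall of a periodic strip of
$Y$ is in $\cW$, so is the other. By Proposition~\ref{p:two}, every
periodic wall of $Y$ through an edge of $\cE$ is in $\cW$.

\smallskip
\emph{Step 1: there are periodic strips $S,S'$ of $Y$ with boundary walls
$W\neq W'$ sharing an edge of $\cE$.}

Suppose not, and let $U$ be the union of the periodic strips of $Y$ with
pair $\omega_0$. Let $\tau$ be a triangle of such a strip, with $e$ its
side on the boundary. By Lemma~\ref{l:strip}, any triangle of $Y$ adjacent
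to $\tau$ lies in a periodic strip with $e$ on its boundary. By assumption
this strip has pair $\omega_0$. So $U$ is a union of components of $Y$, and
these are split, a contradiction.

By Proposition~\ref{p:two}(iv) applied to $W$ and $W'$, it remains to show
that $H_{\omega_0}$ is nonelementary. Suppose that it preserves a set $Z$
consisting of one point of the tree, or of one or two ends. Transporting
$Z$ by projectivities, we obtain a well-defined set $Z_\omega$ for the pair
$\omega$ of each wall of $\cW$. By Proposition~\ref{p:two}(ii), the
distances and directions used below depend only on an edge $e\in\cE$, and
not on the wall $\{t\}\times\RR$ of $\cW$ chosen through $e$. They are also
$\Gamma$-invariant.

\smallskip
\emph{Step 2: the set $Z$ consists of ends, every edge $e\in\cE$ has
valence $2$, and each triangle at $e$ pointing to an end of $Z_\omega$ lies
in $Y$.}

If $Z$ is a point, let $f(e)$ be the distance from $t$ to $Z_\omega$. If
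$Z$ consists of two ends, let $f(e)$ be the distance from $t$ to the line
joining the ends of $Z_\omega$. Let $e$ maximize $f$. Each triangle of $Y$
at $e$ lies in a periodic strip whose other boundary wall is in $\cW$.
Hence it corresponds to a neighbor of $t$ at distance at most $f(e)$ from
the point or the line. There are at least two such neighbors. In a tree
this is impossible for a point, and for a line it forces $f(e)=0$. Then $f$
vanishes on $\cE$, and the triangles of $Y$ at any $e\in\cE$ are exactly
the two which point along the line.

If $Z$ is a single end, call a marked triangle $(\tau,e)$ with $e\in\cE$
\emph{ascending} when $\tau$ points to $Z_\omega$. Exactly one orientation
of an edge of a tree points to a given end. So $\Phi$ exchanges the
ascending marked triangles and the others, and modulo $\Gamma$ they are
equal in number. But each $e\in\cE$ carries at least two marked triangles,
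of which at most one is ascending. It therefore carries exactly two, and
one of them is ascending.

\smallskip
\emph{Step 3: the contradiction.}

By Step 2 and the choice of $e_0$, all edges of $Y$ have valence $2$. A
strip of $Y$ is then determined by one of its marked triangles. So $S$ and
$S'$ contain the two different triangles of $Y$ at a common edge of $W$ and
$W'$. We use the notation of Proposition~\ref{p:two} for these walls. The
projectivity $\theta$ preserves $Z_\omega$ and fixes every edge at $t$. If
$Z_\omega$ consists of two ends, they lie in different directions from $t$.
Hence $\theta$ fixes $Z_\omega$ pointwise. Take $z\in Z_\omega$ and put
$z'=h(z)=h'(z)$. Exchanging the two strips if necessary, we may assume that
$S$ lies on the side of $W$ pointing to $z$.

At a vertex $[L]$ of $W$, denote by a bar the reduction to
$\PP(L/\varpi L)$, and let $\ell=vz$. The three triangles of $S$ at this
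vertex are the flags
\[(\bar v,\bar\ell),\qquad(\bar z,\bar\ell),\qquad(\bar z,\bar D).\]
By Proposition~\ref{p:two}(iii), either $z\in D'$ or $v'\in\ell$.

If $z\in D'$, then $z'=z$. Take the last common vertex of $W$ and $W'$,
where $\bar v=\bar v'$ and $\bar D\neq\bar D'$. Step 2 for the outgoing
edge of $W'$ shows that $(\bar z,\bar D')$ is a triangle of $Y$. The lines
$\bar\ell,\bar D,\bar D'$ are distinct, so the edge $\bar z$ has valence at
least $3$.

If $v'\in\ell$, then $v'z'=\ell$. Take the first common vertex, where
$\bar v\neq\bar v'$ and $\bar D=\bar D'$. Step 2 for the incoming edge of
$W'$ shows that $(\bar v',\bar\ell)$ is a triangle of $Y$. The points
$\bar v,\bar v',\bar z$ are distinct, so the edge $\bar\ell$ has valence at
least $3$. Both cases are impossible.
\end{proof}

\section{Proofs of the main results}

By Selberg's lemma, a finitely generated subgroup of $\PGL_3(\QQ_p)$ is
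virtually torsion-free. A weakly convex cocompact group is finitely
generated, since its orbits are coarsely connected. In characteristic zero,
restriction to a finite index subgroup is injective on $H^1$. We may
therefore assume that $\Gamma$ is torsion-free in all the statements.

\subsection{Limit sets}
We say that $\Gamma$ is \emph{full} if there is a pair $\omega=(v,D)$ such
that $hE_\omega\in\ov\cS$ for all $h\in\SL(D)$, and $\Gamma$ fixes neither
$v$ nor $D$. When $\KK=\QQ_p$, the groups of Theorem~\ref{t:key} are full
by Lemma~\ref{l:dense}. The next proposition thus gives the first assertion
of Theorem~\ref{t:limit}. The converse is proved in Section~\ref{s:ex}.

\begin{proposition}\label{p:min}
A full group acts minimally on the points, on the lines and on the flags of
$\PP$.
\end{proposition}

\begin{proof}
A nonempty closed invariant set $C$ of points contains some $a\neq v$. It
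then contains all the points $hE_\omega a$, that is, the whole line $D$.
Dually, a nonempty closed invariant set of lines contains every line
through $v$. We apply this to the set of lines contained in $C$, and get
$C=\PP$. Minimality on lines follows by duality.

A nonempty closed invariant set $C$ of flags therefore contains a flag
$(a,\ell)$ with $v\notin\ell$. If $\gamma_n\to hE_\omega$, then
$\gamma_n(a,\ell)\to(hE_\omega a,D)$. So $C$ contains all the flags with
line $D$. The lines with this property form a closed invariant set, hence
every line has it.
\end{proof}

\subsection{Weak convexity}
Let $\Gamma$ be weakly convex cocompact, and let $Y$ be a nonempty
connected invariant subgraph of $X$, finite modulo $\Gamma$. The highest
root of the vector distance is a metric on $X$ extending $d$, for which
$\Cc$-geodesics are geodesics. So $\Gamma$ is quasi-isometric to $(Y,d)$.
Moreover there is an integer $c$ such that any two vertices $x,y$ of $Y$
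are joined by a sequence of vertices $z$ of $Y$, with steps of length at
most $c$, all satisfying
\begin{equation}\label{e:rough}
d(x,z)+d(z,y)\leq d(x,y)+c.
\end{equation}

For a pair $\omega=(v,D)$, put $\pi_v[L]=[E_\omega L]$ and
$\pi_D[L]=[L\cap D]$. These maps send adjacent vertices of $X$ to adjacent
or equal vertices of $X_D$. We may thus regard $\pi_v(Y)$ and $\pi_D(Y)$ as
subtrees of $X_D$.

\begin{lemma}\label{l:near}
If $\omega$ is admissible and $t$ is a vertex of $\pi_v(Y)\cap\pi_D(Y)$,
then every vertex of the wall $\{t\}\times\RR$ is within $4c$ of $Y$.
\end{lemma}

\begin{proof}
Let $L=M\oplus N$ represent a vertex of the wall. Choose lattices $L_1,L_2$
representing vertices of $Y$ with $E_\omega L_1=M=L_2\cap D$, and matrices
$g_j\to E_\omega$ representing elements of $\Gamma$. For large $j$,
\[g_jL_1\subset L,\qquad g_jL\subset L_2,\qquad
g_j^2L_1+\varpi L_2=M+\varpi L_2 .\]
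Put $L^+=g_jL_1$ and $L^-=g_j^{-1}L_2$. Then $L^+\subset L\subset L^-$, and
$L^-/L^+$ is cyclic by Nakayama's lemma, say of length $n$. The lattices
between $L^+$ and $L^-$ form a geodesic segment $I$ of length $n$. It
contains $[L]$ and its endpoints are in $Y$.

Let $z$ satisfy \eqref{e:rough} for these endpoints. Put $a=d([L^-],z)$ and
$b=d(z,[L^+])$. There are a lattice $\Lambda$ representing $z$ and an
integer $s$ with
\[\varpi^aL^-\subset\Lambda\subset L^-,\qquad
\varpi^b\Lambda\subset\varpi^sL^+\subset\Lambda .\]
Then $\varpi^{a+b-s}L^-\subset L^+$, so $s\leq a+b-n\leq c$. Hence $z$ is
within $c$ of the vertex $[\Lambda+L^+]$ of $I$. The sequence joining the
endpoints of $I$ thus stays within $c$ of a sequence which runs through $I$
with steps at most $3c$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:convex}]
Suppose that $\Gamma$ is not of Schottky type. Let $\{t\}\times\RR$ be the
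wall of Theorem~\ref{t:key}, with pair $\omega=(v,D)$, and choose $Y$
containing it. Let $h\in H_\omega$. If $\gamma_n\to hE_\omega$, then for
any lattice $L$ and large $n$ we have $E_\omega\gamma_nL=hE_\omega L$ and
$\gamma_n^{-1}L\cap D=h^{-1}(L\cap D)$. So the subtree
$T=\pi_v(Y)\cap\pi_D(Y)$ is $H_\omega$-invariant. It contains $t$, hence
the axis of a hyperbolic element. By Lemma~\ref{l:near}, a flat plane lies
within bounded distance of $Y$, and $\Gamma$ is not word hyperbolic. A
hyperbolic group of Schottky type is virtually free, so the second
assertion is proved.

Now let $\KK=\QQ_p$, so that $\Gamma$ is full. Then $\ov\cS$ contains
endomorphisms of rank one. Their images form a closed invariant set, as do
their kernels. By Proposition~\ref{p:min}, all points and all lines occur.
Let $\omega=(v,D)$ be any admissible pair, let $a\in D$, and let $x$ be a
vertex of $Y$. If $\gamma_n$ tends to a rank one map with image $a$, then
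$\pi_v(\gamma_nx)\to a$. If it tends to a rank one map with kernel $va$,
then $\pi_D(\gamma_n^{-1}x)\to a$. The subtrees $\pi_v(Y)$ and $\pi_D(Y)$
accumulate on every end, so both are equal to $X_D$.

By Lemma~\ref{l:near}, the union $Y'$ of the $P_\omega$, for $\omega$
admissible, lies within bounded distance of $Y$. It is therefore a core. By
Lemma~\ref{l:strip}, every edge $e$ of $Y'$ lies on a periodic wall, so
$Y'$ contains all triangles of $X$ at $e$. Hence $Y'=X$, and $\Gamma$ is
cocompact.
\end{proof}

\subsection{Deformations}
Here $\KK$ is a finite extension of $\QQ_p$. Let $\cA_r$ be the algebra of
power series converging on the closed polydisc of radius $r$ in $\KK^n$,
with its Gauss norm. Let $\cA=\bigcup_{r>0}\cA_r$ be the ring of analytic
germs at $0$. For $f\in\cA$, the norm of $f-f(0)$ in $\cA_r$ tends to $0$
with $r$. We regard an analytic family as a homomorphism
$\rho:\Gamma\to\PGL_3(\cA)$, where $\Gamma$ is finitely generated and
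$\rho_0$ is the inclusion.

Let $\bS$ be the set of matrices which are limits, in $M_3(\cA_r)$ for some
$r$, of invertible matrices representing elements of $\rho(\Gamma)$. It is
closed under products and under multiplication by units of $\cA$. Suppose
that $A\in\bS$ and that $A(0)$ is of wall type. The simple eigenvalue
$\lambda_3$ extends analytically, so $A$ is block diagonal in some basis of
$\cA^3$, and the projection $E(A)$ is defined. The congruence in the proof
of Lemma~\ref{l:power} holds in $\cA_r$ for small $r$, so $E(A)\in\bS$.
Consequently every element of $\cS$ is the value at $0$ of an element of
$\bS$.

Fix a projection $E\in\bS$ of rank two. After conjugating $\rho$ by an
element of $\GL_3(\cA)$ with value $1$ at $0$, we may assume that $E$ is
constant, equal to $E_\omega$ for a pair $\omega=(v,D)$. Let $\bH$ be the
group of $h\in\PGL(D\otimes\cA)$ such that $hE$ and $h^{-1}E$ lie in $\bS$.
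Let $\bH(0)\subset\PGL(D)$ be its group of values at $0$.

\begin{lemma}\label{l:lift}
\begin{enumerate}
\item If $\omega$ is admissible, then $\bH(0)$ contains $H_\omega$.
\item If the closure of $\bH(0)$ contains $\PSL(D)$, then so does $\bH(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $uE\in\bS$, with $u\in\GL(D\otimes\cA)$ and $u(0)=1$. For
small $r$, the powers $u^s$, $s\in\ZZ_p$, are defined over $\cA_r$ and are
limits of positive powers of $u$. So they all lie in $\bH$.

Let $h_0\in H_\omega$. Lift $h_0E$ and $h_0^{-1}E$ to $\bS$, and multiply
the lifts by $E$ on both sides. We get elements $hE$ and $h'E$ of $\bS$.
The remark applies to $u=h'h$, so $h^{-1}E=u^{-1}h'E$ lies in $\bS$. This
proves (i).

For (ii), choose $u_1,\dots,u_N\in\bH$ whose values at $0$ are close to $1$
and have logarithms forming a $\QQ_p$-basis of $\lsl(D)$. The values at $0$
of the elements
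\begin{equation}\label{e:chart}
u_1^{s_1}\cdots u_N^{s_N}\in\bH,\qquad s_i\in\ZZ_p,
\end{equation}
give an analytic chart of $\PGL(D)$ near $1$. Thus $\bH(0)$ is open, hence
closed.
\end{proof}

\begin{proposition}\label{p:torsion}
Suppose that the closure of $\bH(0)$ contains $\PSL(D)$, that $\Gamma$
fixes neither $v$ nor $D$, and that $\rho$ has rank at least $2$. Then
there are $t_j\to0$ and $\gamma_j\in\Gamma$ such that
$\rho_{t_j}(\gamma_j)$ has order $3$.
\end{proposition}

The idea is to make the traces of an element and of its inverse vanish
together. Each vanishing will come from an incidence between a limit point
and a limit line. We first show that these incidences detect all
infinitesimal deformations.

Note that $\Gamma$ is full. Replace $\bH$ by the preimage of $\PSL(D)$,
onto which it maps by Lemma~\ref{l:lift}. We also write $v$ for a vector
spanning $v$, and $\rho(\gamma)$ for a matrix representing $\rho(\gamma)$.
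Let $\varphi$ be the linear form with kernel $D$ and $\varphi(v)=1$. Fix
$c_0\in\Gamma$ with $c_0D\neq D$. For $h\in\bH$, and $c\in\Gamma$ not
fixing the point $v$, put
\[f_{h,c}=\varphi\bigl(\rho(c_0)\,hE\,\rho(c)\,v\bigr)\in\cA .\]

\begin{lemma}\label{l:rigid}
Let $\xi\in\KK^n$. Suppose that $d_0f_{h,c}(\xi)=0$ whenever
$f_{h,c}(0)=0$. Then the image of $\xi$ in $H^1(\Gamma,\lsl_3(\KK))$ is
zero.
\end{lemma}

\begin{proof}
Let $\KK[\eps]$ be the ring of dual numbers. We apply to all objects the
homomorphism $\cA\to\KK[\eps]$, $f\mapsto f(0)+\eps\,d_0f(\xi)$, and denote
by $\bH_\eps$ the image of $\bH$. On the projective line of
$D\otimes\KK[\eps]$, let $a_c$ be the point spanned by $E\rho(c)v$, and let
$b$ be the kernel of $\varphi\circ\rho(c_0)$. The hypothesis says that
$ha_c=b$ as soon as $ha_c\equiv b$ modulo $\eps$. Now $\bH_\eps$ is
transitive modulo $\eps$. It follows that all the $a_c$ lie in the orbit
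$O=\bH_\eps b$, and that $O$ has exactly one point above each point of
$\PP(D)$.

An element of $\bH_\eps$ which is trivial modulo $\eps$ fixes $O$
pointwise, so it is trivial. Hence
\[\bH_\eps=\{(1+\eps\beta(g))g\ :\ g\in\PSL(D)\}\]
for a cocycle $\beta$ with values in $\lsl(D)$. By \eqref{e:chart}, $\beta$
is $\QQ_p$-analytic near $1$. We apply Whitehead's first lemma to the
semisimple $\QQ_p$-Lie algebra $\lsl(D)$: after a change of basis, $\beta$
vanishes on an open subgroup $U$. The cocycle identity then shows that
$\beta(g)$ is fixed by $U\cap gUg^{-1}$, so $\beta=0$. In this basis
$\bH_\eps=\PSL_2(\KK)$. The stabilizer of a point of $\PP^1(\KK)$ fixes no
other point above it, so $O=\PP^1(\KK)$.

Thus any four lines joining $v$ to points $\rho(c)v$, and distinct modulo
$\eps$, have their cross ratio in $\KK$. By equivariance the same holds
with any $\rho(\gamma)v$ in place of $v$. The orbit $\Gamma v$ is dense in
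$\PP$, so it contains a projective frame $\gamma_1v,\dots,\gamma_4v$.
Conjugate $\rho$ by an element trivial modulo $\eps$, so that the four
points $\rho(\gamma_i)v$ are defined over $\KK$. Suppose that $\gamma v$ is
on none of the six lines of the frame. By the cross ratio property, the
lines from $\rho(\gamma_1)v$ and from $\rho(\gamma_2)v$ to $\rho(\gamma)v$
are defined over $\KK$, hence so is $\rho(\gamma)v$. By density, each
$\delta\in\Gamma$ maps some projective frame of such points to another.
Therefore $\rho(\delta)\in\PGL_3(\KK)$, and the deformation along $\xi$ is
trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:torsion}]
By Lemma~\ref{l:rigid} there are two functions $f_i=f_{h_i,c_i}$, $i=1,2$,
which vanish at $0$ and have independent differentials there.

Call $(A,A')$ a \emph{limit couple} if, for some sequence $\gamma_j$ in
$\Gamma$, there are matrices representing $\rho(\gamma_j)$ and
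$\rho(\gamma_j)^{-1}$ which converge to $A$ and $A'$ in some $M_3(\cA_r)$.
Limit couples are preserved by exchanging the two terms, and by the product
$(A,A')(B,B')=(AB,B'A')$. For $A\in\bS$, the adjugate matrix gives a limit
couple $(A,\adj A)$.

Put $Q=\adj E=v\otimes\varphi$ and $A_i=\rho(c_0)h_iE\rho(c_i)$. Then
\[(Q,E)\,(A_i,\adj A_i)\,(Q,E)=(f_iQ,\,N_i),\qquad N_i=E(\adj A_i)E .\]
Up to a unit, $\adj A_i$ is $\rho(c_i)^{-1}Q\rho(c_0)^{-1}$. Since $c_i$
moves $v$ and $c_0$ moves $D$, we have $N_i(0)=x_i\otimes\psi_i$ for a
nonzero vector $x_i$ and a nonzero form $\psi_i$. For
$\delta,\delta'\in\Gamma$, we obtain the limit couple
\[\bigl(\,f_1\,Q\rho(\delta)N_2\rho(\delta'),\ \
f_2\,\rho(\delta')^{-1}Q\rho(\delta)^{-1}N_1\,\bigr).\]
Its two traces are $u_1f_1$ and $u_2f_2$, where
\[u_1(0)=\varphi(\delta x_2)\,\psi_2(\delta'v),\qquad
u_2(0)=\varphi(\delta^{-1}x_1)\,\psi_1(\delta'^{-1}v).\]
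By Proposition~\ref{p:min}, every finite index subgroup of $\Gamma$ is
irreducible. So none of the four factors vanishes identically on the
identity component of the Zariski closure of $\Gamma$. We can therefore
choose $\delta,\delta'$ such that $u_1$ and $u_2$ are units.

Let $\gamma_j$ be a sequence defining this limit couple, and let $T_j$ be
the couple of traces of the corresponding matrices. Then $T_j$ converges in
Gauss norm to $T=(u_1f_1,u_2f_2)$, which vanishes at $0$ and is a
submersion there. Restrict to a suitable plane of $\KK^n$, change linear
coordinates and decrease $r$. We may then assume that $t-T(t)$ has Gauss
norm less than $r$, and so has $t-T_j(t)$ for large $j$. This last map is a
contraction of the polydisc. Its fixed point $t_j$ satisfies $T_j(t_j)=0$
and $\|t_j\|\leq\|T_j(0)\|\to0$. A matrix representing
$\rho_{t_j}(\gamma_j)$ has trace zero, and so has its inverse. It is not
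scalar, and by the Cayley--Hamilton theorem its cube is scalar.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:def}]
Take the wall of Theorem~\ref{t:key}, an element $g\in\Gamma$ translating
it forward, and $E=E(\rho(g))$. By Lemmas~\ref{l:dense}
and~\ref{l:lift}(i), Proposition~\ref{p:torsion} applies. As $\Gamma$ is
torsion-free, $\gamma_j^3$ is a nontrivial element of the kernel of
$\rho_{t_j}$.
\end{proof}

\subsection{Surface groups}
\begin{proof}[Proof of Theorem~\ref{t:surf}]
Let $\Gamma=\pi_1\Sigma$. A representation of $\Gamma$ is discrete and
faithful if and only if it sends no nontrivial element into the compact
open subgroup $\SL_3(\cO)$. This is a closed condition. Suppose that it
holds on a nonempty open set $U$. The representations in $U$ are also
discrete and faithful in $G$. The group $\Gamma$ is not of Schottky type,
so Theorem~\ref{t:key} applies to each of them.

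Let $\rho_0\in U$, with pair $\omega=(v,D)$ given by that theorem. An
endomorphism commuting with $\rho_0(\Gamma)$ commutes with $\cS$. It
preserves $v$ and $D$, and it is scalar on $D$ because $H_\omega$ is
nonelementary. As $\rho_0(\Gamma)$ does not fix $v$, it is scalar. At a
representation with $H^0(\Gamma,\lsl_3)=0$, the variety
$\Hom(\Gamma,\SL_3)$ is smooth, its tangent space is the space of cocycles,
and $\dim H^1=8|\chi(\Sigma)|$ \cite{Gol}. So a chart of $U$ at $\rho_0$ is
an analytic family $(\rho_t)$, of rank at least $2$ at each of its points.

Let $g\in\Gamma$ translate the wall forward. Put $E=E(\rho(g))$, made
constant as before, so that $\rho(g)|_D\in\bH$. By Lemma~\ref{l:lift}(i)
there are $h_1,h_2\in\bH$ whose values at $0$ are hyperbolic with no common
fixed end. On a small polydisc this remains true, the limits defining
$h_i^{\pm1}E$ converge, $\rho_t(g)$ is of wall type, and $\rho_t(\Gamma)$
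fixes neither $v$ nor $D$. Let $\alpha(t)^{\pm1}$ be the ratios of the two
eigenvalues of $\rho_t(g)$ on $D$.

We claim that the analytic function $\alpha+\alpha^{-1}$ is not constant.
Otherwise, for some constant $\alpha_0$, the regular function
$\prod_{i\neq j}(\lambda_i-\alpha_0\lambda_j)$ of the eigenvalues of the
image of $g$ would vanish near $\rho_0$. The variety $\Hom(\Gamma,\SL_3)$
is absolutely irreducible in characteristic zero \cite{RBC}, so this
function would vanish identically. The trivial representation gives
$\alpha_0=1$. But then $g$ would have a multiple eigenvalue in every
representation of characteristic zero. This is false for the symmetric
square of a Fuchsian representation.

The image of $\alpha+\alpha^{-1}$ thus has nonempty interior in $\KK$.
Choose $t$ such that $\alpha(t)+\alpha(t)^{-1}$ generates $\KK$ over
$\QQ_p$ and $\alpha(t)$ is not a root of unity. Then $\rho_t(g)|_D$
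generates an infinite relatively compact subgroup of $\PGL(D)$. So
Lemma~\ref{l:dense} applies to the group generated by $\rho_t(g)|_D$,
$h_1(t)$ and $h_2(t)$. Proposition~\ref{p:torsion}, for the family
recentered at $t$, gives a nonfaithful representation in $U$, a
contradiction.
\end{proof}

\subsection{Complements}\label{s:ex}
We finally prove the converse in Theorem~\ref{t:limit}, by a variant of the
ping-pong argument of \cite{DKT}. All finite free products of groups
$\ZZ\times F_n$ embed in $(\ZZ\times F_2)*\ZZ$, so it is enough to treat
this group. We use the maximum norm on vectors and matrices.

Let $F\subset\SL_2(\KK)$ be the free group generated by two hyperbolic
elements of translation length $8$ whose axes are at distance $4$. Let
$o_1$ be a vertex of the first axis, at distance $4$ from the segment
joining the axes. Then $d(o_1,fo_1)\in4\ZZ$ for all $f\in F$, and $o_1$ has
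a neighbor $o$ outside the minimal subtree of $F$. Choose coordinates in
which $o=[\cO^2]$ and $o_1$ corresponds to the line spanned by $(1,1)$
modulo $\varpi$. For $f\neq1$ we have $d(o,fo)=2m$ with $m$ odd, and the
segments from $o$ to $f^{\pm1}o$ pass through $o_1$. So the reduction of
$\varpi^mf$ has this line as image and as kernel, and
$|f_{11}|=\|f\|=|\varpi|^{-m}$. Hence every $\delta\neq1$ in
$\Delta=\varpi^{2\ZZ}F\simeq\ZZ\times F_2$ satisfies
$|\delta_{11}|=\|\delta\|\neq1$.

Let $\Delta$ act on $V$ by the matrices $\diag(\delta,1)$. Put $x=(1,0,1)$,
$\psi(y)=y_1-y_3$ and $\nu([y])=|\psi(y)|/\|y\|$. Let $U$ be the image of
$x+\varpi\cO^3$ in $\PP$. Every $\delta\neq1$ maps $U$ into $\{\nu=1\}$.
Put $w=\varpi^{-3}x+(1,0,0)$, so that $\psi(w)=1$, and let $s$ be the
automorphism whose powers are
\[s^ny=y+(\varpi^n-1)\psi(y)\,w .\]
For $n\neq0$, $s^n$ maps $\{\nu\geq|\varpi|\}$ into
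$U\cap\{\nu\leq|\varpi|^2\}$. Every nonempty reduced word of
$\Delta*\langle s\rangle$ therefore moves the nonempty open set
$U\cap\{\nu=|\varpi|\}$ off itself. So this free product embeds discretely
in $G$, with a wandering open set. \qed

\end{document}
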